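# Isoperimetric sets in $\mathbb R^N$ with density $(1\pm|x|^2)^\gamma$, and the isoperimetric problem for Cauchy measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the isoperimetric problem for the generalized Cauchy measures $(1+|x|^2)^{-\beta}dx$, for every dimension $N\ge2$, every $\beta>N/2$ and every volume, and we find all the minimizers. If $\beta<N$, they are centered balls and their complements. If $\beta>N$, the radial symmetry breaks: as the volume approaches half of the total, the centered balls give way to explicit off-center balls, and finally to half-spaces. The main tool is a quantity which is monotone along the generating curve of a minimizer. It also solves the problem for the densities $(1+|x|^2)^\gamma$ and $(1-|x|^2)_+^\gamma$, for every $\gamma>0$. As an application we obtain an exact concentration inequality.

## 1. Introduction

Let $f$ be a density on $\mathbb R^N$, $N\geq 2$. The weighted volume and perimeter of a set $E$ are
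$$|E|_f=\int_E f\,dx,\qquad P_f(E)=\int_{\partial^*E}f\,d\mathcal H^{N-1},$$
and $E$ is *isoperimetric* if it minimizes $P_f$ among the sets of its own volume.

Cinti and Pratelli [CP] studied three general questions about such sets: existence, boundedness and regularity. Much is now known about all three; see [MP, DFP] for existence and [BCS] for the optimal regularity with Hölder densities. They also pointed out that the minimizers can be identified only in very special cases, and this is the question we address.

The main solved cases are the Gaussian density [Bo, ST], the uniform density on a ball [BS], the densities $|x|^p$ [DDNT, BBCLT], and the radial log-convex densities [Ch]. For two different power weights, the optimality of stable centered balls was recently proved in [FLZ].

A basic family missing from this list is
$$f(x)=(1+|x|^2)^{-\beta},\qquad \beta>N/2 .$$
After normalization these are the generalized Cauchy measures, or, up to scaling, the multivariate Student distributions with $2\beta-N$ degrees of freedom. They are the standard model of a heavy-tailed measure. The problem on the line is covered by [BH]. For $N\geq2$, isoperimetric inequalities with non-optimal constants were proved in [BL, CGGR], but to our knowledge the minimizers were not known. These densities are neither log-convex nor log-concave. They are also not bounded away from zero, so the boundedness theorem of [CP] does not apply to them.

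We solve the problem for this family and for two companion families.

**Theorem 1.1.** *Let $f$ be either $(1+|x|^2)^{-\beta}$ with $\beta>N/2$, or $(1\pm|x|^2)_+^\gamma$ with $\gamma>0$. Then isoperimetric sets exist for all volumes, and inside $\{f>0\}$ the boundary of each of them is a single sphere or a single hyperplane.*

Theorems A, B and C below say exactly which spheres occur. The Gaussian density, the densities $|x|^p$ and the uniform density on a ball are all limits of these families after rescaling, and our minimizers tend to the known ones.

As in [Ch, BBCLT], spherical symmetrization reduces the problem to a planar curve. Instead of following the shape of this curve, we show that a single quantity is monotone along it and vanishes at both ends. The quantity is the Wronskian of the Jacobi field of the rotations and of a weighted version of the test function of Wang and Xia [WX]. The proof does not use this interpretation. Monotonicity gives no information for $N/2<\beta\le N-1$. In that range we compare with the round sphere through a radial change of variables, a device used for power weights in [DHHT].

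The paper is organized as follows. Section 1.1 states the main theorems, and Section 1.2 collects the results we quote. Section 2 contains the monotonicity formula and the resulting list of candidates. Theorem A is proved in Section 3, and Theorems B and C in Section 4. Section 5 gives the application to concentration.

### 1.1. Notation and statements of the main theorems

We write
$$w=1+\sigma|x|^2,\qquad \sigma=\pm1,\qquad \Omega=\{w>0\},\qquad f=w^\gamma\ \text{ in }\Omega,\qquad m=N-1+\gamma .$$
All sets are contained in $\Omega$ and are identified up to null sets. We put $Z=|\Omega|_f$. If $Z<\infty$, a set is isoperimetric if and only if its complement is.

Besides the centered balls $B_r$, two families of sets appear. For $\sigma=1$ we set
$$G_t=\{|x|^2-1<2tx_1\}\quad(0\le t<\infty),\qquad G_\infty=\{x_1>0\}.$$
Thus $G_t$ is the ball with center $te_1$ and radius $\sqrt{1+t^2}$, and $G_0=B_1$. For $\sigma=-1$ we set
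$$C_t=\{x\in B_1:\ |x|^2+1<2tx_1\}\quad(1<t<\infty),\qquad C_\infty=B_1\cap\{x_1>0\}.$$
These sets are cut out of $B_1$ by a sphere or hyperplane orthogonal to $\partial B_1$.

**Theorem A (Cauchy measures).** *Let $f=(1+|x|^2)^{-\beta}$ with $\beta>N/2$, and let $Z/2\le v<Z$. Up to rotations, and up to complements when $v=Z/2$, the isoperimetric sets of volume $v$ are exactly the following.*

1. *If $\beta<N$: the centered ball of volume $v$.*
2. *If $\beta=N$: the centered ball of volume $v$ when $v>Z/2$, and all the sets $G_t$, $0\le t\le\infty$, when $v=Z/2$.*
3. *If $\beta>N$, in which case $|B_1|_f>Z/2$: the centered ball of volume $v$ when $v\ge|B_1|_f$, and the unique $G_t$ of volume $v$ when $v<|B_1|_f$. For $v=Z/2$ this is the half-space $G_\infty$.*

In particular, the only isoperimetric sets with unbounded boundary are the half-spaces through the origin, and they are optimal exactly when $\beta\ge N$.

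**Theorem B (Growing densities).** *Let $f=(1+|x|^2)^\gamma$ with $\gamma>0$. Up to rotations, there is exactly one isoperimetric set of each volume $v>0$. It is a centered ball if $v\le|B_1|_f$, and one of the balls $G_t$ otherwise.*

For $\gamma=1$ and $N=2,3$, these off-center spheres appear in the study by Gwynne and Cox of the densities $|x|^p+a$.

**Theorem C (Compactly supported densities).** *Let $f=(1-|x|^2)_+^\gamma$ with $\gamma>0$, and let $0<v\le Z/2$. Up to rotations, the only isoperimetric set of volume $v$ is the set $C_t$ of that volume.*

### 1.2. Known facts about isoperimetric sets

If $Z<\infty$, isoperimetric sets exist for all volumes. Indeed, a minimizing sequence converges in $L^1_{\rm loc}(\Omega)$ up to a subsequence, the volume passes to the limit by dominated convergence, and $P_f$ is lower semicontinuous. For $\sigma=1$ and $\gamma>0$ we use the following result.

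**Theorem 1.2** ([MP]). *If $f$ is a positive, smooth, radial, increasing density on $\mathbb R^N$ which diverges at infinity, then isoperimetric sets exist for all volumes and are bounded.*

Let $\nu$ be the outer normal of $E$. We denote by $A$ the second fundamental form of $\partial E$ and by $H$ its trace, positive on balls.

**Theorem 1.3** ([Mo, RCBM]). *Let $f$ be smooth and positive in $\Omega$, and let $E$ be isoperimetric. Then $\Sigma=\partial E\cap\Omega$ is a smooth hypersurface outside a closed set of dimension at most $N-8$, which is empty if $N\le 7$. Its tangent cones are area minimizing, and a point is regular if one of them is a hyperplane. There is one constant $\lambda$ such that, at all regular points,*
$$H+\partial_\nu\log f=\lambda. \tag{1.1}$$
*Moreover, every smooth $u$ with compact support in the regular part and with $\int_\Sigma uf=0$ satisfies*
$$Q(u):=\int_\Sigma\Big(|\nabla u|^2-|A|^2u^2+D^2\log f(\nu,\nu)\,u^2\Big)f\ \ge0. \tag{1.2}$$

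The *spherical symmetrization* $E^*$ of $E$ meets each sphere $\partial B_r$ in the cap centered at $re_1$ with the same area as $E\cap\partial B_r$. Let $\vartheta(r)\in[0,\pi]$ be the opening angle of this cap.

**Theorem 1.4** ([CPS]; for the inequality see also [MP]). *For radial $f$ one has $|E^*|_f=|E|_f$ and $P_f(E^*)\le P_f(E)$. Suppose that $P_f(E^*)=P_f(E)<\infty$, and that $\{0<\vartheta<\pi\}$ is an open interval on which $\vartheta$ is smooth. Then $E$ is a rotation of $E^*$.*

This follows by applying [CPS, Theorems 1.1 and 1.2] to the sets $E\cap B_R$. Those theorems concern the Euclidean perimeter, but the inequality there holds over every Borel set of radii. It can therefore be integrated against $f$, and equality of the weighted perimeters forces equality of the Euclidean ones in every ball $B_R\subset\subset\Omega$.

## 2. The monotonicity formula and the list of candidates

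Consider a hypersurface of revolution around the $x_1$-axis which satisfies (1.1). It is generated by a curve in the half-plane $\{(x_1,\rho):\rho>0\}$, with unit normal $\nu=(\nu_1,\nu_\rho)$. We parametrize the curve by arclength, with tangent $\tau=(\nu_\rho,-\nu_1)$, and we put
$$r=|x|,\qquad h=x\cdot\nu,\qquad j=x\cdot\tau=rr'.$$
Define $k_1,k_2,k_0$ by
$$\nu'=k_1\tau,\qquad k_2=\frac{\nu_\rho}{\rho},\qquad k_0=\partial_\nu\log w=\frac{2\sigma h}{w}.$$
The principal curvatures are $k_1$ and $k_2$, the latter with multiplicity $N-2$. Hence (1.1) reads
$$k_1+(N-2)k_2+\gamma k_0=\lambda. \tag{2.1}$$
Finally, set
$$a=k_1-k_0,\qquad b=k_2-k_0,\qquad T=\lambda-mk_0=a+(N-2)b,\qquad U=\rho^{N-1}(k_1-k_2).$$

**Lemma 2.1.** *The function $\mathcal M=w^{\gamma+1}UT$ satisfies*
$$\mathcal M'=-2\sigma\rho^{N-1}w^\gamma\,j\,D,\qquad D:=m\big(a^2+(N-2)b^2\big)-T^2. \tag{2.2}$$
*If $\gamma>0$, then $D\ge\gamma a^2$. If $m<0$, then $D\le ma^2$.*

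*Proof.* We have $h'=k_1j$, $w'=2\sigma j$ and $\nu_\rho'=k_1\rho'$. Therefore
$$k_2'=(k_1-k_2)\frac{\rho'}{\rho},\qquad k_0'=a\,\frac{w'}{w}. \tag{2.3}$$
Differentiating (2.1) gives $(k_1-k_2)'=-(N-1)k_2'-\gamma k_0'$, so that
$$U'=-\gamma\rho^{N-1}a\,\frac{w'}{w},\qquad T'=-ma\,\frac{w'}{w}.$$
Since $k_1-k_2=a-b$, we obtain
$$\mathcal M'=\rho^{N-1}w^\gamma w'\Big[(\gamma+1)(a-b)T-\gamma aT-ma(a-b)\Big].$$
Because $\gamma+1=m-(N-2)$, the first two terms in the bracket add up to
$$T\big(a-(\gamma+1)b\big)=T^2-mbT.$$
The bracket is thus $T^2-m\big(bT+a^2-ab\big)=-D$, which proves (2.2).

The bound for $m<0$ is immediate. The bound for $\gamma>0$ follows from the Cauchy–Schwarz inequality $T^2\le(N-1)\big(a^2+(N-2)b^2\big)$. ∎

**Proposition 2.2.** *Assume either that $\gamma>0$, or that $\sigma=1$ and $m<0$. Let $E$ be isoperimetric, with $0<|E|_f<Z$. Then $E$ or its complement is, up to a rotation,*

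- *a ball $B_r$ with $\gamma(1-r^2)\ge0$, or one of the sets $G_t$, if $\sigma=1$;*
- *one of the sets $C_t$, if $\sigma=-1$.*

*Proof.* By Theorem 1.4, $E^*$ is isoperimetric too. Until the last step we assume $E=E^*$.

*Step (i). The generating curves.*

The singular set of $\Sigma$ is invariant under the rotations around the axis and has dimension at most $N-8$, so it lies on the axis. A tangent cone at a point of the axis is invariant as well, hence it is a union of cones $\{x_1=c\rho\}$. For $N\ge3$ such a cone is minimal only if $c=0$. So $\Sigma$ is smooth everywhere, and by symmetry it meets the axis orthogonally.

Let $\Gamma$ be a connected component of the generating curve. By (2.1), it solves an analytic ordinary differential equation. The function $j=\nu\cdot(-\rho,x_1)$ is $r$ times the component of $\nu$ in the direction of increasing polar angle. Since the slices of $E$ are caps centered on the positive $x_1$-axis, we have $j\ge0$.

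By analyticity, either $j\equiv0$ or $j$ has only isolated zeros. In the first case $\Gamma$ generates a centered sphere. In the second case $r$ is strictly increasing along $\Gamma$. Then $\Gamma$ starts on the axis, and it either ends on the axis or leaves every compact subset of $\Omega$.

*Step (ii). In the second case, $\mathcal M$ vanishes identically.*

By Lemma 2.1, $\mathcal M$ is monotone along $\Gamma$. It suffices to show that at each end it tends to zero along some sequence. At an end on the axis, $T$ is bounded and $U=\rho^{N-1}k_1-\rho^{N-2}\nu_\rho\to0$, so $\mathcal M\to0$. Two other kinds of end are possible.

*Case I: $\sigma=1$ and $r\to\infty$.* By Theorem 1.2 this requires $\gamma=-\beta$ with $\beta>N-1$. We have $|k_0|\le2/r$, so $T$ is bounded.

If $N\ge3$, then (2.1) and $|k_2|\le1/\rho$ give $|U|\le Cr^{N-1}$. Hence $|\mathcal M|\le Cr^{N+1-2\beta}$, which tends to zero because $2\beta>2N-2\ge N+1$.

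If $N=2$, then $k_1\to\lambda$ by (2.1). As $h'=k_1rr'$ and $|h|\le r$, necessarily $\lambda=0$. Then $|T|+|k_1|\le C/r$ and $|U|\le C$, so $|\mathcal M|\le Cr^{1-2\beta}\to0$.

*Case II: $\sigma=-1$ and $r\to1$.* Here $|T|\le C/w$ and $|k_1-k_2|\le C(1/\rho+|h|/w)$, so
$$|\mathcal M|\le C\big(w^\gamma+\rho\,|h|\,w^{\gamma-1}\big). \tag{2.4}$$
If $\rho/w$ stays bounded along a sequence, then $\mathcal M\to0$ along it.

Otherwise $\rho/w\to\infty$. Regard all quantities as functions of $r$, and choose $r_i\to1$ such that $\rho/w$ attains at $r_i$ its minimum over $[r_i,1)$. By (2.1),
$$(hw^\gamma)'=w^\gamma\big(\lambda-(N-2)k_2\big)\,rr'.$$
Since $hw^\gamma\to0$ as $r\to1$, we get
$$\big(|h|w^\gamma\big)(r_i)\le C\int_{r_i}^1\frac{w^\gamma}{\rho}\,dr\le C\,\frac{w(r_i)}{\rho(r_i)}\int_{r_i}^1w^{\gamma-1}dr\le C\,\frac{w(r_i)^{\gamma+1}}{\rho(r_i)}.$$
Inserting this in (2.4) gives $|\mathcal M(r_i)|\le Cw(r_i)^\gamma\to0$.

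*Step (iii). The shape of each component.*

In the second case of Step (i), we now have $jD\equiv0$ by (2.2). Hence $a\equiv0$ by Lemma 2.1, and (2.3) shows that $k_1=k_0$ is constant. So $\Gamma$ is an arc of a circle or of a line, starting orthogonally from the axis.

For a hyperplane, $k_0=0$ means that it passes through the origin. On a sphere with center $c$ and radius $R$, oriented outward, we have
$$h=R+c\cdot\nu,\qquad w=1+\sigma\big(|c|^2+R^2+2R\,c\cdot\nu\big).$$
Thus $k_0=1/R$ is equivalent to $R^2=|c|^2+\sigma$. Up to a reflection, $\Gamma$ therefore generates $\partial G_t$ or $\partial C_t\cap B_1$. On these spheres, the left side of (1.1) for the outward orientation equals $m/R$.

In the first case, $\Gamma$ generates some $\partial B_r$. Apply (1.2) with $u=x_1$ on this component and $u=0$ on the others. The first two terms cancel, and we find
$$0\le\frac{d^2}{dr^2}\log f=\frac{2\gamma\sigma(1-\sigma r^2)}{w^2}.$$
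This is impossible for $\sigma=-1$. For $\sigma=1$ it means $\gamma(1-r^2)\ge0$. In that situation, the left side of (1.1) for the outward orientation is
$$\eta(r)=\frac{N-1}{r}+\frac{2\gamma r}{1+r^2},$$
and it has the same sign as $m$. This is clear for $\gamma>0$. For $m<0$ we have $r\ge1$, hence $\eta(r)\le m/r<0$.

*Step (iv). There is only one component.*

Let $\sigma=1$. All the spheres found in Step (iii) enclose the origin. A hyperplane through the origin meets each of them, so if it occurs it is the only component. Otherwise the components are nested spheres. On two consecutive ones, the outer normal of $E$ points once outward and once inward. By Step (iii), the values of $\lambda$ on them would have opposite signs, contradicting Theorem 1.3.

Let $\sigma=-1$. Every component crosses $\partial B_r$ transversally along a parallel, for all $r$ close to $1$. The slice of $E$ is a cap, which is bounded by a single parallel. So again there is only one component.

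*Step (v). Removing the symmetrization.*

We have proved the statement for $E^*$. If $E^*$ is radial, then $E=E^*$. In all the other cases $\{0<\vartheta<\pi\}$ is an open interval on which $\vartheta$ is smooth, so $E$ is a rotation of $E^*$ by Theorem 1.4. ∎

To compare the candidates, we need the volume and perimeter of $G_t$.

**Lemma 2.3.** *Let $\sigma=1$. On $[0,\infty)$, the function $t\mapsto|G_t|_f$ is strictly increasing if $\gamma>-N$, constant if $\gamma=-N$, and strictly decreasing if $\gamma<-N$. If $Z<\infty$, it tends to $|G_\infty|_f=Z/2$; if $\gamma>0$, it tends to $\infty$. Moreover, for $\gamma=-\beta$ and $0\le t\le\infty$,*
$$P_f(G_t)=2^{-\beta}\int_{\mathbb S^{N-1}}(1+s\,\omega_1)^{\beta-N+1}\,d\mathcal H^{N-1}(\omega),\qquad s=\frac{t}{\sqrt{1+t^2}}\in[0,1]. \tag{2.5}$$

*Proof.* The stereographic projection $x\mapsto(2x/w,\,z)$, where $z=2/w-1$, has conformal factor $2/w=1+z$. It maps $G_t$ to a hemisphere. Consequently all the sets $G_t$ have the same measure with respect to $w^{-N}dx$.

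If $t<t'$, then $G_t\setminus G_{t'}\subseteq B_1$, while $G_{t'}\setminus G_t$ is disjoint from $B_1$. These two sets have the same positive measure with respect to $w^{-N}dx$. The monotonicity follows because $f\,dx=w^{\gamma+N}\cdot w^{-N}dx$. The limits follow from dominated convergence and from Fatou's lemma, respectively.

Finally, $f\,d\mathcal H^{N-1}$ corresponds to $2^{-\beta}(1+z)^{\beta-N+1}$ times the area measure on the sphere. On the image of $\partial G_t$, which is a great sphere, $z$ is distributed as $s\omega_1$. This gives (2.5). ∎

## 3. Proof of Theorem A

Here $\sigma=1$, $\gamma=-\beta$ and $m=N-1-\beta$. We write $p(r)=P_f(B_r)$, and we denote by $\bar r$ the radius with $|B_{\bar r}|_f=Z/2$. The proof is divided into three parts. In the first two, $m<0$. By Proposition 2.2, the candidates are then the balls $B_r$ with $r\ge1$, the sets $G_t$, and their complements.

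**Part I. The case $\beta\ge N$.**

Let $\beta>N$. By Lemma 2.3, as $t$ goes from $0$ to $\infty$ the volume of $G_t$ decreases strictly from $|B_1|_f$ to $Z/2$. The balls $B_r$ with $r>1$ realize each volume in $(|B_1|_f,Z)$ once. The complements of all these sets have volume at most $Z/2$. So for each $v\ge Z/2$ there is exactly one candidate up to rotations. Since a minimizer exists, it is that candidate.

Let $\beta=N$. Then every $G_t$ has volume $Z/2$, and for $v>Z/2$ the only candidate is the centered ball. For $v=Z/2$ the candidates are the sets $G_t$ and their complements. The integrand in (2.5) is now $1+s\omega_1$, so they all have the same perimeter, and they are all isoperimetric.

**Part II. The case $N-1<\beta<N$.**

By Lemma 2.3, $|G_t|_f<Z/2$ for every finite $t$. In particular $\bar r>1$.

*Step (i). The half-space is worse than $B_{\bar r}$.* We claim that
$$P_f(G_\infty)>p(\bar r). \tag{3.1}$$

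If $N=2$, then $|\mathbb R^2\setminus B_r|_f=Z(1+r^2)^{1-\beta}$, so $(1+\bar r^2)^{1-\beta}=1/2$. Since $\beta<2$,
$$p(\bar r)=\frac{\pi\bar r}{1+\bar r^2}\le\frac\pi2=\int_{\mathbb R}\frac{dy}{(1+y^2)^2}<P_f(G_\infty).$$

Let $N\ge3$, so that $2\beta>N+1$. Up to complements, the only candidates of volume $Z/2$ are $B_{\bar r}$ and $G_\infty$. It therefore suffices to show that $G_\infty$ violates (1.2). On $\Sigma=\mathbb R^{N-1}$ we have
$$Q(u)=\int\Big(|\nabla u|^2-\frac{2\beta}{w}u^2\Big)f .$$
Since $2\beta>N+1$, polynomials of degree at most two are $f$-integrable on $\Sigma$. They are also approximated by their cut-offs, both in $L^1(f)$ and in the norm $\big(\int(|\nabla u|^2+u^2/w)f\big)^{1/2}$. So (1.2) would extend to those with zero mean, after correcting the mean of the cut-offs by small multiples of a fixed bump function.

Let $u_0=|x|^2-1$. A direct computation gives
$$f^{-1}\operatorname{div}(f\nabla u_0)+\frac{2\beta}{w}u_0=2m.$$
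Hence the bilinear form associated with $Q$ satisfies $Q(u_0,u)=-2m\int uf$ for all such polynomials $u$. Integrating $\operatorname{div}(x\,w^{1-\beta})$ over $\Sigma$, we find
$$\int|x|^2f=\frac{N-1}{2\beta-N-1}\int f>\int f,$$
where we used $\beta<N$. So $\int u_0f>0$, and there is $c>0$ such that $u=1-cu_0$ has zero mean. Then $Q(u_0,u)=0$, and
$$Q(u)=Q(1,u)=Q(1)+2mc\int f<0,$$
because both terms are negative. This proves (3.1).

*Step (ii). Conclusion.* Let $|B_r|_f=v\ge Z/2$, so that $r\ge\bar r$. We have $p'=\eta\,p<0$ on $[1,\infty)$, and thus $p(r)\le p(\bar r)$.

The exponent in (2.5) lies in $(0,1)$. The integral is therefore an even and concave function of $s$, hence nonincreasing on $[0,1]$. By (3.1),
$$P_f(G_t)\ge P_f(G_\infty)>p(r)\qquad\text{for all }t .$$
This excludes the sets $G_t$ and their complements.

The only other competitor is the complement of a ball $B_{r'}$ with $1\le r'\le\bar r$. Its perimeter is $p(r')\ge p(\bar r)\ge p(r)$, with equality only if $v=Z/2$.

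**Part III. The case $N/2<\beta\le N-1$.**

*Step (i). A radial map onto the sphere.* Put $c=\frac{2\beta}{N-1}-1\in(0,1]$. Let
$$y(r)=K\,r\,w^{-(1+c)/2},$$
where $K$ is chosen so that $\max y=1$. Then $(y/r)^{N-1}=K^{N-1}f$. The function
$$\zeta=\frac{ry'}{y}=\frac{1-cr^2}{1+r^2}$$
decreases from $1$ to $-c$, and in terms of it
$$y^2=(1-\zeta)\Big(1+\frac\zeta c\Big)^c. \tag{3.2}$$
Differentiating (3.2) with respect to $\zeta$ and integrating back from $\zeta=0$, we obtain
$$1-y^2=\zeta^2S(\zeta),\qquad S(\zeta)=\Big(1+\frac1c\Big)\int_0^1\xi\Big(1+\frac{\xi\zeta}{c}\Big)^{c-1}d\xi .$$
Since $c\le1$, the function $S$ is nonincreasing. Moreover, Bernoulli's inequality in (3.2) gives $y^2\le1-\zeta^2$, that is, $S\ge1$.

Let $\theta:(0,\infty)\to(0,\pi)$ be the increasing bijection with $\sin\theta=y$. Then
$$\theta'=\frac yr\,S(\zeta)^{-1/2}.$$
Consequently $\theta$ is smooth, $0<\theta'\le y/r$, and $\theta'$ is strictly decreasing in $r$.

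Define $\Theta(r\omega)=\big(\omega\sin\theta(r),\cos\theta(r)\big)\in\mathbb S^N$. This map stretches by $\theta'$ in the radial direction and by $y/r$ in the other directions. Denoting by $\operatorname{Per}$ and $\operatorname{Vol}$ the perimeter and volume on the round sphere, we get
$$\operatorname{Per}(\Theta E)\le K^{N-1}P_f(E),\qquad \operatorname{Vol}(\Theta E)=K^{N-1}\int_E\theta'(|x|)\,f\,dx. \tag{3.3}$$
The first inequality is an equality for centered balls. The two poles play no role, since points are negligible for the perimeter.

*Step (ii). Conclusion.* Let $|E|_f=|B_r|_f\ge Z/2$, and put $F=\mathbb R^N\setminus B_r$. Both $E$ and its complement $E^c$ have weighted volume at least $|F|_f$. Since $\theta'$ is positive and strictly decreasing, (3.3) gives
$$\min\big\{\operatorname{Vol}(\Theta E),\operatorname{Vol}(\Theta E^c)\big\}\ge\operatorname{Vol}(\Theta F),$$
with equality only if $E$ or $E^c$ coincides with $F$.

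The set $\Theta F$ is a spherical cap. Caps are isoperimetric on $\mathbb S^N$, and their perimeter increases strictly with the volume up to the hemisphere. Hence
$$K^{N-1}P_f(E)\ge\operatorname{Per}(\Theta E)\ge\operatorname{Per}(\Theta F)=K^{N-1}p(r).$$
Equality forces either $E=B_r$, or $E=F$ and $v=Z/2$. This completes the proof of Theorem A. ∎

## 4. Proof of Theorems B and C

*Proof of Theorem B.* By Theorem 1.2, isoperimetric sets exist and are bounded. By Proposition 2.2, each of them is, up to a rotation, a ball $B_r$ with $r\le1$ or a ball $G_t$ with $0<t<\infty$. The first family realizes each volume in $(0,|B_1|_f]$ exactly once. By Lemma 2.3, the second realizes each larger volume exactly once. ∎

*Proof of Theorem C.* The sets $C_t$ increase strictly with $t$, and their volumes fill $(0,Z/2]$. Their complements have volume greater than $Z/2$, except for the complement of $C_\infty$, which is a rotation of $C_\infty$. So Proposition 2.2 leaves exactly one candidate for each $v\le Z/2$, up to rotations, and a minimizer exists. ∎

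Theorem 1.1 follows from Theorems A, B and C.

## 5. An application to concentration

For $\beta\le N$, an enlargement of an optimal ball of volume at least $Z/2$ is again an optimal ball. Theorem A can therefore be integrated.

**Theorem 5.1.** *Let $\mu=Z^{-1}(1+|x|^2)^{-\beta}dx$ with $\beta>N/2$, and let $\bar r$ be the median of $|x|$. If $\beta\le N$, then every $1$-Lipschitz function $g$ with median $M$ satisfies*
$$\mu\big(g>M+t\big)\le\mu\big(|x|>\bar r+t\big)\qquad\text{for all }t\ge0,$$
*with equality for $g=|x|$. If $\beta>N$, this inequality is false.*

*Proof.* Let $V(t)=|\{g\le M+t\}|_f$. As long as $V(t)<Z$, define $R(t)\ge\bar r$ by $|B_{R(t)}|_f=V(t)$. By the coarea formula and Theorem A, for almost every such $t$,
$$p(R)R'=V'\ge P_f(\{g\le M+t\})\ge p(R).$$
So $R'\ge1$ almost everywhere. Since $R$ is nondecreasing, $R(t)\ge\bar r+t$, which is the claim. When $V(t)=Z$ there is nothing to prove.

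If $\beta>N$, Theorem A gives $P_f(G_\infty)<p(\bar r)$. The inequality then fails for $g=x_1$ and small $t>0$. ∎
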